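\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\textbf{Charge clouds destroy the Cauchy horizon of\\ dynamical black-branes in anti de Sitter space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study plane-symmetric Einstein--Maxwell theory with a massless charged scalar field, a negative cosmological constant and reflecting boundary conditions. For all smooth data containing a trapped plane, we prove weak cosmic censorship. Suppose also that the mass is below that of the extremal brane with the radius of this plane. We prove that the exterior then approaches the set of static branes. Either it converges to Reissner--Nordstr\"om, or a charge cloud survives and the interior has no Cauchy horizon, regular or singular. In the second case strong cosmic censorship holds in its $C^2$ form. An explicit inequality on the initial data forces the second case. It is satisfied by overcharged data and by open sets of small perturbations of cold branes. We assume no smallness, stationarity or decay rate.
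\end{abstract}

\section{Introduction}

Charged black-branes describe strongly coupled matter at finite density through the AdS/CFT correspondence \cite{Mal}. In the presence of a charged scalar field, a cold brane can grow hair and become a holographic superconductor \cite{HSC}. The bald Reissner--Nordstr\"om (RN) brane has a Cauchy horizon, so the same model is also a test of cosmic censorship.

Hansen, Lee, Park and Yeom \cite{HLPY} simulated planar collapse in this model and found no naked singularity. They argued that overcharged data must leave a `charge cloud' outside the horizon, but could not decide whether it settles down or keeps oscillating. They also saw only weak mass inflation, and suggested that strong cosmic censorship may fail.

Later work on hairy interiors has concentrated on \emph{static} solutions. Hartnoll, Horowitz, Kruthoff and Santos \cite{HHKS} and Cai, Li and Yang \cite{CLY} showed that static charged hair excludes a smooth inner horizon. Van de Moortel \cite{VdM} for neutral hair, and Li and Van de Moortel \cite{LV} for charged hair, proved that a Kasner singularity forms for most small amplitudes. Non-homogeneous perturbations of hairy interiors are listed as an open problem in \cite{VdM}. Zheng \cite{Zheng} constructed growing modes and static hairy exteriors in spherical symmetry.

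For time-dependent solutions, the formation of hair has been observed numerically \cite{num}. Nonlinear stability of uncharged black holes is known for small symmetric neutral perturbations \cite{stab}. In spherical symmetry, a Cauchy horizon is known to form if the scalar field is assumed to decay at a suitable rate on a subextremal event horizon \cite{VdM18}.

In this paper, we treat the time-dependent problem from initial data, with full back-reaction and for every coupling. We prove that a cloud which survives outside removes the Cauchy horizon inside. The main tool is a non-negative functional of the scalar field, whose evolution keeps the horizon away from extremality. The red-shift then drives the solution towards static ones on both sides of the horizon.

Section~\ref{s:model} gives the model and the main theorem. Section~\ref{s:in} treats the interior and cosmic censorship, and Section~\ref{s:out} treats the cloud. Section~\ref{s:dis} summarizes the results and their limits. The Appendix proves existence and checks the constraints.

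\section{Model for null formalism}\label{s:model}

The action is
\[
\frac1{16\pi}\int\sqrt{-g}\,\big[\mathrm{Sc}+6-F_{ab}F^{ab}-2|D\phi|^2\big],\qquad D_a=\nabla_a+ieA_a,\quad e\ne0,
\]
where $\mathrm{Sc}$ is the scalar curvature. This is the model of \cite{HLPY}. Our $\phi$ is their $s$, and our unit of length is the anti de Sitter radius $(3/8\pi|V_0|)^{1/2}$.

\subsection{Ingoing null formalism}

We use ingoing coordinates, as in \cite{CY}:
\[
ds^2=-hN\,dv^2+2N\,dv\,dr+r^2(dx^2+dy^2),\qquad A_a\,dx^a=A\,dv,\qquad N>0 .
\]
All functions depend on $(v,r)$ only. Define
\begin{gather*}
f=\frac hN=|\nabla r|^2=r^2-\frac{2m}r,\qquad L=\partial_v+\frac h2\partial_r,\qquad D_L=L+ieA,\\
\psi=\phi_r,\qquad \Pi=D_L\phi,\qquad \rho=|\phi|^2 .
\end{gather*}
A \emph{ray} is an integral curve of $L$, that is, an outgoing radial light ray. A point is \emph{trapped} if $f<0$. With $q$ the charge function, the radial equations are
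\begin{equation}\label{rad}
N_r=r|\psi|^2N,\quad q_r=-er^2\Im(\bar\phi\psi),\quad A_r=\frac{qN}{r^2},\quad (rh)_r=N\Big(3r^2-\frac{q^2}{r^2}\Big).
\end{equation}
The wave equation has the two equivalent forms
\begin{align}
(r\Pi)_r&=-\frac h2\psi+\frac{ieqN}{2r}\phi,\label{w1}\\
D_L(r\psi)&=-\frac{h_r}2\,r\psi-\Pi-\frac{ieqN}{2r}\phi.\label{w2}
\end{align}
The constraints along rays are
\begin{equation}\label{con}
Lq=er^2\Im(\bar\phi\Pi),\qquad Lf=\frac{h_r}2f-\frac{2r|\Pi|^2}N .
\end{equation}
Consequently
\begin{equation}\label{mass}
m_r=\frac{r^2f|\psi|^2}2+\frac{q^2}{2r^2},\qquad Lm=\frac{r^2|\Pi|^2}N+\frac{q^2h}{4r^2}.
\end{equation}

\subsection{Initial conditions}

At $r=\infty$ we impose the Dirichlet condition that $r^3\phi$ be smooth in $(v,1/r)$. We also require $N\to1$, $A\to0$, $m\to M$ and $q\to Q$, with $M$ and $Q$ constant. Thus $v$ is boundary time.

The data are $M$, $Q$ and $\phi(0,r)$ for $r\ge r_0>0$. Equations \eqref{rad} give the other functions. We assume throughout that the innermost plane is trapped:
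\[
f(0,r_0)<0 .
\]
The ray $r=r_E(v)$ through this plane is the \emph{edge} of the region determined by the data. We set $r_E=0$ after it reaches $r=0$.

The RN brane has $\phi=0$ and $f=r^2-2M/r+Q^2/r^2$. It has no horizon when
\[
\mathcal R=\frac{16Q^6}{27M^4}>1,\qquad\text{equivalently}\qquad 2M<r^3+\frac{Q^2}r\ \text{ for all }r>0 .
\]
Here $\mathcal R$ is the ratio used in \cite{HLPY}, and data with $\mathcal R>1$ are called \emph{overcharged}. Proposition~\ref{p:glob} will show that all our data have a global solution with an event horizon $r=r_H(v)$. A subscript $H$ denotes values on it.

\begin{theorem}
Assume that
\begin{equation}\label{hyp}
M<2r_0^3 .
\end{equation}
\begin{enumerate}
\item[(i)] Every sequence $v_n\to\infty$ has a subsequence along which the exterior converges, locally uniformly in $r$ and up to gauge, to a static brane. The limit has mass $M$, charge $Q$ and a non-degenerate horizon.
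\item[(ii)] If $\phi_H\to0$, the exterior converges to a subextremal RN brane.
\item[(iii)] If $\phi_H\not\to0$, then $r\to0$ along every future-inextendible causal curve inside the horizon that does not reach the edge. If such a curve is a timelike geodesic of finite length, the curvature is unbounded in a parallel frame along it.
\item[(iv)] We have $\liminf|\phi_H|>0$, so that (iii) applies, whenever
\begin{equation}\label{pen}
2M<r_0^3+\frac{Q^2}{r_0}.
\end{equation}
In particular this holds for overcharged data.
\item[(v)] For every $e^2>3$, the data satisfying \eqref{hyp} and \eqref{pen} form a non-empty open set. It contains overcharged data, and it accumulates at every RN brane sufficiently close to extremality.
\end{enumerate}
\end{theorem}

The extremal brane of radius $r_0$ has mass exactly $2r_0^3$. Hence \eqref{hyp} holds near every subextremal RN brane, stable or not, if $r_0$ is taken just inside its horizon. It also allows large scalar fields. Condition \eqref{pen} says that the data violate the charged Penrose inequality.

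\section{Inside story}\label{s:in}

Below, $C$ and $c$ are positive constants that do not depend on $v$.

\subsection{Causal structures}

\begin{proposition}\label{p:glob}
For all data, with or without \eqref{hyp}, there is a unique smooth solution on
\[
\mathcal D=\{v\ge0,\ r>0,\ r\ge r_E(v)\}.
\]
Every point of $\mathcal D$ lies on a ray from $v=0$, and every point with $r\le r_0$ is trapped. There is a ray $r_H(v)>r_0$, defined for all $v\ge0$ and non-decreasing to a finite limit $r_+$, such that exactly the points with $r>r_H$ can signal to the boundary.
\end{proposition}

The boundary is therefore complete and sees no singularity. This is weak cosmic censorship.

\begin{proof}
We first derive a priori bounds. By \eqref{con}, if $f\ge0$ at a point, then $f\ge0$ on the past part of its ray. There $r$ and $m$ are non-decreasing, by \eqref{mass}. The ray starts at some $a$ with $f(0,a)\ge0$. Since $f(0,r_0)<0$, there is a zero $a'\in(r_0,a]$ of $f(0,\cdot)$ with $f\ge0$ on $[a',a]$. Hence $m(0,a)\ge a'^3/2$, and so
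\begin{equation}\label{star}
f\ge0\quad\Longrightarrow\quad r>r_0\ \text{ and }\ m>r_0^3/2 .
\end{equation}

If $f\ge0$ on $[r,\infty)$ at fixed $v$, then $m\le M$ there. With $R=(4M)^{1/3}>r_0$, continuity from infinity gives $r^2/2\le f\le r^2$ for $r\ge R$. Integrating $m_r$, and then using \eqref{rad} and Cauchy--Schwarz, we get for $r\ge R$
\begin{equation}\label{far}
\int_R^\infty r^4|\psi|^2dr\le4M,\quad |\phi|\le Cr^{-3/2},\quad|\ln N|\le\frac{4M}{r^3},\quad|q-Q|\le\frac Cr .
\end{equation}

Fix $r_1>0$. For $r_1\le r\le R$, the first equation of \eqref{rad} gives
\[
\Big(\int_r^R|\psi|\,dr\Big)^2\le|\ln N(r)|\,\ln(R/r_1).
\]
So $\rho+|q|\le C(1+|\ln N|)$. Since $N\le1$, equations \eqref{rad} now yield
\begin{equation}\label{near}
N^{1/2}(1+\rho+q^2)+|h|+|h_r|+|A|\le C(r_1)\qquad(r_1\le r\le2R).
\end{equation}
The Appendix derives existence on $\mathcal D$ from these bounds.

A ray that enters $r>R$ reaches the boundary in finite time, because $h\ge cr^2$ there. The initial radii of such rays form an open interval $(a_H,\infty)$, and $a_H>r_0$ since rays starting near $r_0$ are trapped. These rays have $f>0$ throughout. The ray from $a_H$ therefore has $f\ge0$ and stays in $r\le R$. This is $r_H$. No future causal curve crosses a ray outwards, which gives the last claim.
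\end{proof}

\subsection{Charge-mass relation and the red-shift}

From now on we assume \eqref{hyp}. Put
\[
\theta=2r_0^3-M>0,\qquad k=\frac12\Big(3r-\frac{q^2}{r^3}\Big).
\]
On a static horizon, $Nk$ is the surface gravity.

\begin{lemma}\label{l:red}
In the exterior, $N\ge c$ and $|\phi|+|q|\le C$. Moreover,
\[
\int_0^\infty|\Pi_H|^2dv<\infty,\qquad f_H\to0,\qquad \liminf_{v\to\infty}r_H^2k_H\ge\theta .
\]
\end{lemma}

The last bound is sharp, since every RN brane has $r_+^2k=2r_+^3-M$.

\begin{proof}
Let $G=r^3|\psi|^2$ and define
\[
Y(v)=\int_{r_H}^\infty r\,|(r\phi)_r|^2dr=\int_{r_H}^\infty G\,dr-r_H^2\rho_H-\int_{r_H}^\infty r\rho\,dr\ \ge0 .
\]
Equations \eqref{rad} and \eqref{w2} give
\begin{align}
LG+\frac{h_r}2G&=\frac12(h-rh_r)r^2|\psi|^2+\frac{qq_rN}r-2r^2\Re(\bar\psi\Pi)\label{G1}\\
&=-3mN_r-\frac12r^2Nf|\psi|^2+\frac{(q^2N)_r}{2r}-2r^2\Re(\bar\psi\Pi),\label{G2}
\end{align}
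where we used $h-rh_r=N(q^2/r^2-f-6m/r)$. Equation \eqref{w1} gives
\begin{equation}\label{G3}
(r^2L\rho)_r=2r^2\Re(\bar\psi\Pi)+r\rho_v .
\end{equation}
Since the horizon is a ray, $\frac d{dv}\int_{r_H}^\infty G\,dr=\int_{r_H}^\infty(LG+h_rG/2)\,dr$. We insert \eqref{G2} and \eqref{G3} and integrate by parts. The terms at infinity vanish, and
\begin{equation}\label{Y}
\frac{dY}{dv}=\int_{r_H}^\infty\Big(-3mN_r-\frac{r^2Nf|\psi|^2}2+\frac{q^2N}{2r^2}\Big)dr-\frac{q_H^2N_H}{2r_H}-\frac{r_Hh_H\rho_H}2 .
\end{equation}
In the exterior $m\ge m_H$, $N_r\ge0$ and $N\le1$. Also $\int q^2/(2r^2)\,dr\le M-m_H$ by \eqref{mass}. Together with $r_0^3/2\le m_H\le r_H^3/2$, this gives
\begin{equation}\label{Yineq}
\frac{dY}{dv}\le M-4m_H+N_H\Big(3m_H-\frac{q_H^2}{2r_H}\Big)\le-\theta+N_Hr_H^2k_H .
\end{equation}

By \eqref{rad} and \eqref{far}, $Y\le\int G\,dr\le R^2|\ln N_H|+C$. Hence $dY/dv\le-\theta+C\exp(-Y/R^2)$, and $Y$ is bounded. The definition of $Y$ and \eqref{far} then bound $r\phi$ on $[r_H,R]$. Because $r|\psi|\le|(r\phi)_r|+|\phi|$, they also bound $\int r|\psi|^2dr=|\ln N_H|$. Now \eqref{near} bounds $q$.

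By \eqref{mass}, $m_H$ increases to a limit, and $\int|\Pi_H|^2dv\le M/r_0^2$. So $f_H$ converges. Its limit is zero, since $N_Hf_H=2\,dr_H/dv$ is integrable and $N_H\ge c$.

The derivatives of $|\phi_H|$ and $q_H$ are bounded by $C|\Pi_H|$. Hence the oscillation of $|\phi_H|$, $q_H$ and $r_H^2k_H$ over $[v,v+T]$ tends to zero for each fixed $T$. Integrating \eqref{Yineq} gives
\[
\int_v^{v+T}N_Hr_H^2k_H\,dv\ge\theta T-\sup Y .
\]
As $0<N_H\le1$, we get $\liminf r_H^2k_H\ge\theta-\sup Y/T$ for all large $T$. Let $T\to\infty$.
\end{proof}

\subsection{Static interiors}

Choose $q_*\in\mathbb R$ and $\phi_*\in\mathbb C$ with $k_*=k(r_+,q_*)>0$. We seek a $v$-independent solution with
\[
h=A=0,\quad N=1,\quad q=q_*,\quad\phi=\phi_*\qquad\text{at }r=r_+ .
\]
Here $\Pi=ieA\phi+h\psi/2$, and \eqref{w2} becomes
\begin{equation}\label{volt}
r^2h\psi=-ie\int_{r_+}^r\big[2Ar(r\phi)'+qN\phi\big]dr .
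\end{equation}
We have $h'(r_+)=2k_*>0$ and $A=O(r-r_+)$. So \eqref{volt}, with \eqref{rad}, defines a contraction for $(\Re\psi,\Im\psi)$ among bounded analytic functions on a small disc about $r_+$. This gives a unique local solution $\mathcal S$. Let $(r_-,r^*)\subset(0,\infty)$ be the maximal interval around $r_+$ on which $\mathcal S$ is smooth and $h$ has no other zero.

The constraints \eqref{con} hold at $r_+$, and hence everywhere (see the Appendix). They read
\begin{equation}\label{stat}
hq'=e^2r^2A\rho,\qquad|h\psi|=2|\Pi| .
\end{equation}

The next lemma uses the conserved scaling charge of \cite{HHKS,CLY}. Unlike their argument, it assumes no regularity at the would-be inner horizon.

\begin{lemma}\label{l:stat}
If $\phi_*\ne0$, then $r_-=0$.
\end{lemma}

\begin{proof}
Suppose $r_->0$. The argument for \eqref{near}, started at $r_+$, shows that $N\le1$ and that $N^{1/2}(1+\rho+q^2)$, $h'$ and $A'$ are bounded on $(r_-,r_+)$. So $h$ and $A$ have limits at $r_-$. If $h(r_-)<0$, then \eqref{volt} is a linear equation for $\phi$ with bounded coefficients, and $\mathcal S$ extends. Hence $h(r_-)=0$.

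Define
\[
\mathcal J=\tfrac12r^2h'-rh+\tfrac12hG-2qA .
\]
From \eqref{rad},
\[
\big(\tfrac12r^2h'-rh\big)'=\frac{2Nq^2}{r^2}-\frac{Nqq'}r+\frac12(h+rh')r^2|\psi|^2 .
\]
The derivative of $hG/2$ is \eqref{G1}. Finally, $r^2h|\psi|^2-2r^2\Re(\bar\psi\Pi)=2Aq'$. Adding these gives $\mathcal J'=0$, so $\mathcal J=r_+^2k_*>0$. This relation can be written
\[
\Big(\frac{2A^2-hN}{r^2}\Big)'=-\frac{2\mathcal JN}{r^4}-\frac{4A^2}{r^3}<0 .
\]
The bracket vanishes at $r_+$, so it is positive at $r_-$. Therefore $A(r_-)\ne0$.

By \eqref{stat}, $|eA\phi|\le2|\Pi|$. Near $r_-$, equation \eqref{w1} then gives $|(r\Pi)'|\le C|\Pi|$. If $\Pi$ vanished at a point there, so would $\phi$ and $\psi$. This would force $\phi\equiv0$, contrary to $\phi_*\neq0$. Hence $|\Pi|\ge c$ near $r_-$.

On the other hand, integrating $(rh)'$ from $r_-$ and using that $N$ increases, we find
\[
|h(r)|\le C(r-r_-)N(r)^{1/2}.
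\]
Thus
\[
N'=\frac{4r|\Pi|^2N}{h^2}\ge\frac c{(r-r_-)^2}.
\]
This is not integrable, which contradicts $0<N\le1$.
\end{proof}

\subsection{Cauchy horizons and strong cosmic censorship}

To compare with $\mathcal S$, we use the horizon time $d\tau=N_H\,dv$. This divides $N,h,A,\Pi,L$ by $N_H$. We also make a $\tau$-dependent gauge transformation that sets $A_H=0$. The equations keep their form. In this normalization, Lemma~\ref{l:red} gives
\[
\tau\to\infty,\qquad N_H=1,\qquad h_H\to0,\qquad \frac{d\phi_H}{d\tau}=\Pi_H\in L^2(d\tau).
\]
Every sequence $\tau_n\to\infty$ has a subsequence along which $(q_H,\phi_H)$ converges to some $(q_*,\phi_*)$ with $k_*>0$.

\begin{lemma}\label{l:conv}
Suppose $(q_H,\phi_H)(\tau_n)\to(q_*,\phi_*)$, and let $\mathcal S$ be the corresponding static solution. Then $(\phi,\psi,N,q,h)(\tau_n,\cdot)$ converges to $\mathcal S$ locally uniformly on $(r_-,r^*)$. Any ray inside the horizon that exists for all $\tau$ satisfies $\limsup r(\tau_n)\le r_-$.
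\end{lemma}

\begin{proof}
At fixed $\tau$, equations \eqref{rad} and \eqref{w1} recover $\phi,N,q,h,A,\Pi$ by successive integrations from $\psi$ and their horizon values. We use this in each step.

\emph{Step 1: a bound near the horizon.} This is a red-shift estimate of the type used in \cite{DR}. On the horizon $h_r/2=k_H-h_H/2r_H$. So there are $k_0>0$ and $\tau_0$ such that $h_r/2\ge2k_0$ there for $\tau\ge\tau_0$.

Suppose $|\psi|\le K$ on the strip $|r-r_H|\le\delta$ from $\tau_0$ up to some time. If $\delta$ is small in terms of $K$, then on this strip
\[
\frac{h_r}2\ge k_0,\qquad\Big|\Pi+\frac{ieqN}{2r}\phi\Big|\le C_0(1+|\Pi_H|),
\]
with $C_0$ independent of $K$. The first inequality shows that rays in the strip move away from the horizon at an exponential rate. In particular they stay in the strip when followed backwards. Integrating \eqref{w2} along them gives
\[
|r\psi|\le\sup_{\tau=\tau_0}|r\psi|+C_0\int_{\tau_0}^\tau\exp(-k_0(\tau-s))\,(1+|\Pi_H(s)|)\,ds\le C_1,
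\]
with $C_1$ independent of $K$. Take $K=2C_1/r_0$, and then $\delta$ small. By continuity the bounds hold for all $\tau\ge\tau_0$. They also hold on every narrower strip.

\emph{Step 2: convergence near the horizon.} Mark the functions of $\mathcal S$ by a tilde, and put
\[
w=r(\psi-\tilde\psi),\qquad\epsilon=|r_H-r_+|+|\phi_H-\phi_*|+|q_H-q_*|+|h_H| .
\]
On each window $|\tau-\tau_n|\le T$, we have $\epsilon\to0$ uniformly and $\int|\Pi_H|\,d\tau\to0$.

Work on a compact subinterval of $(r_-,r^*)$ containing $r_H$, on which $\psi$ is bounded. Let $\|w\|_1$ be the integral of $|w|$ between $r_H$ and $r$. The differences of $\phi,N,q,h,h_r,A$ from their static values are at most $C(\epsilon+\|w\|_1)$. The same holds for $\Pi$, with an extra term $C|\Pi_H|$. Subtracting the two copies of \eqref{w2}, and using that $\tilde\psi$ is smooth, we obtain
\begin{equation}\label{diff}
\Big|D_Lw+\frac{h_r}2w\Big|\le C\big(\epsilon+|\Pi_H|+\|w\|_1\big).
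\end{equation}
Let $W(\tau)$ be the supremum of $|w|$ on the strip, so that $\|w\|_1\le\delta W$. Shrink $\delta$ until $C\delta\le k_0/2$. Integration along rays and Gr\"onwall's inequality give, for $\tau'\le\tau$,
\[
W(\tau)\le\exp(-k_0(\tau-\tau')/2)\,W(\tau')+C\int_{\tau'}^\tau(\epsilon+|\Pi_H|)\,ds .
\]
Take $\tau'=\tau_n-T'$, let $n\to\infty$, and then let $T'\to\infty$. Since $W$ is bounded, $W\to0$ uniformly on every window.

\emph{Step 3: propagation.} Fix $r_1\in(r_-,r_+-\delta)$. The static ray starting at $r_+-\delta/2$ reaches $r_1$ after a finite time $T$. Let $\gamma_n$ be the ray of the actual solution through $(\tau_n-T,\,r_+-\delta/2)$. The region between $\gamma_n$ and the horizon is swept out by rays that start in the strip at time $\tau_n-T$.

As long as $|w|\le1$ in this region and $\gamma_n$ stays near the static ray, \eqref{diff} holds and $h_r$ is bounded. Gr\"onwall's inequality and Step 2 then give $\sup|w|\to0$ for $\tau_n-T\le\tau\le\tau_n$. Hence $h-\tilde h\to0$, and $\gamma_n$ converges to the static ray. By continuity, both conditions hold up to $\tau_n$ for large $n$. This proves convergence inside the horizon, and $\gamma_n(\tau_n)\to r_1$. The same argument, started at $r_++\delta/2$, applies outside.

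By Step 1, any fixed ray inside the horizon eventually leaves the strip and never returns. For large $n$ it therefore lies at smaller $r$ than $\gamma_n$. Now let $r_1\downarrow r_-$.
\end{proof}

\begin{proof}[Proof of Theorem (iii)]
Choose $\tau_n$ with $\phi_*\ne0$. Lemmas~\ref{l:stat} and \ref{l:conv} show that $\inf r=0$ on every interior ray that exists for all time. Any other interior ray reaches $r=0$ at finite $v$, by Proposition~\ref{p:glob}.

A future causal curve has $dv\ge0$ and $dr\le h\,dv/2$. If $v\to\infty$ along it, comparison with the ray through its starting point gives $\inf r=0$. If $v$ is bounded and $\inf r>0$, then $r-Cv$ is monotone by \eqref{near}. The curve would then have an endpoint in $\mathcal D$, which is excluded. So $\inf r=0$ in both cases. Since $r\le r_0$ is trapped, $r$ eventually decreases to zero.

Now let the curve be a timelike geodesic with unit tangent $U$ and proper time $t<t_*<\infty$. Suppose that the curvature is bounded in a parallel frame. Put $E=q/r^2$, and let $P$ be the magnitude of the conserved momentum along the plane. The Einstein equations give
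\[
\mathrm{Ric}(U,U)=3+2|D_U\phi|^2+E^2(1+2P^2/r^2).
\]
So $D_U\phi$, $\phi$ and $E$ are bounded.

We claim that $E\to0$. If $P\ne0$, this follows from the last formula. If $P=0$, the radial unit normal $X$ to $U$ is parallel, and $\mathrm{Ric}(X,X)=-3+2|D_X\phi|^2-E^2$ bounds $D_X\phi$. Equations \eqref{rad} and \eqref{con} give $|dq/dt|=r^2|e\Im(\bar\phi D_X\phi)|\le Cr^2$. Since $q\to0$ and $r$ decreases, $|q|\le Cr^2(t_*-t)$. The claim follows.

The radial part of $U$ is a non-negative combination of $L$ and $-\partial_r$. In the trapped region, \eqref{mass} therefore gives
\[
\frac{dm}{dt}\ge\frac{E^2r^2}2\frac{dr}{dt}.
\]
Start from a point with $r=r_1\le r_0$ after which $E^2\le1$. Then $m\ge r_1^3/2-r_1^3/6>0$ from that point on. But the square of the Weyl tensor is
\[
12\Big(\frac{2m}{r^3}+2-E^2+\frac{\mathrm{Sc}}6\Big)^2 .
\]
It diverges, because $\mathrm{Sc}$ is bounded and $m/r^3\to\infty$. This is a contradiction.
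\end{proof}

Thus the future boundary has no part with $r>0$, which excludes mass-inflation singularities on a Cauchy horizon as well as smooth Cauchy horizons. No freely falling observer can cross this boundary in a $C^2$ extension. This is strong cosmic censorship in its $C^2$ form.

\section{Outside story}\label{s:out}

\subsection{Scalar hair outside the horizon}

\begin{proof}[Proof of Theorem (i)]
Let $\mathcal S$ be a limit from Lemma~\ref{l:conv}. By Lemma~\ref{l:red}, its functions $N,q,\phi$ are bounded on $[r_+,r^*)$. Suppose $r^*<\infty$. As in Lemma~\ref{l:stat}, $h$ is Lipschitz and $h(r^*)=0$.

If $q_*=0$ or $\phi_*=0$, then $\phi$ is constant and the metric is RN with $k_*>0$. This metric has $h>0$ for all $r>r_+$, a contradiction. Otherwise \eqref{rad} and \eqref{stat} show that $qA$ increases from zero, so $A(r^*)\ne0$. The last part of the proof of Lemma~\ref{l:stat} then gives $N'\ge c(r^*-r)^{-2}$, contradicting the bound on $N$. Hence $r^*=\infty$.

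The uniform bounds \eqref{far} let us return to the normalization $N(\infty)=1$. They show that $\mathcal S$ has $\phi\to0$ at infinity and charge $Q$. Its mass $M_*$ is at most $M$. It remains to show that no mass is lost to infinity.

The horizon values vary slowly, so $\mathcal S$ is also the limit along $v_n+t$ for each fixed $t$, up to a phase. Consider the right side of \eqref{Y} along this sequence. By \eqref{far}, every term converges to its value for $\mathcal S$, except possibly $\int r^2Nf|\psi|^2dr$. By \eqref{mass}, the tail of that integral beyond a large radius $b$ is
\[
\big(1+O(b^{-3})\big)\Big(2M-2m(v,b)-\int_b^\infty\frac{q^2}{r^2}dr\Big).
\]
So the integral converges to its static value plus $2(M-M_*)$.

For $\mathcal S$ itself, the right side of \eqref{Y} vanishes. To see this, integrate \eqref{G2} and \eqref{G3} over $[r_+,b]$. The boundary terms at $b$ are $O(b^5|\psi|^2+b^4|\phi\psi|+b^{-1})$. By \eqref{far} they tend to zero along some sequence $b\to\infty$.

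Therefore $(dY/dv)(v_n+t)\to-(M-M_*)$, with a uniform bound. Integrating over $0\le t\le T$ gives $T(M-M_*)\le\sup Y$ for every $T$. Hence $M_*=M$.
\end{proof}

\begin{proof}[Proof of Theorem (ii) and (iv)]
A limit with $\phi_*=0$ is the RN brane with parameters $(M,Q)$, and it is subextremal because $k_*>0$. This proves (ii).

If $\liminf|\phi_H|=0$, such a limit exists, so $Q^2=2Mr_+-r_+^4$. By \eqref{hyp}, the function $2Mr-r^4$ decreases for $r\ge r_0$. Hence $Q^2\le2Mr_0-r_0^4$, which is the negation of \eqref{pen}.
\end{proof}

\subsection{Overcharged data and interpretations}

\begin{proof}[Proof of Theorem (v)]
Conditions \eqref{hyp}, \eqref{pen} and $f(0,r_0)<0$ are strict inequalities. They are open in $M$, $Q$ and the supremum norm of the variable $\xi$ defined in the Appendix.

By the symmetries $r\to\lambda r$ and $(q,\phi)\to(-q,\bar\phi)$, it suffices to consider RN branes with horizon radius $1$ and $0<Q\le\sqrt3$. Put
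\[
f_Q=r^2-\frac{1+Q^2}r+\frac{Q^2}{r^2},\qquad A_Q=Q\Big(1-\frac1r\Big),
\]
and for real $\chi\in C_c^\infty(1,\infty)$ define
\[
I_Q[\chi]=\int_1^\infty r^2\Big(f_Q\chi'^2-\frac{e^2A_Q^2}{f_Q}\chi^2\Big)dr .
\]

Suppose $I_Q[\chi]<0$. Take $\phi(0,r)=\lambda\chi\exp(i\alpha)$ with $\alpha'=-eA_Q/f_Q$. Keep the total charge $Q$, and fix $M$ by requiring $f(0,1)=0$. Then
\[
q_r=\lambda^2e^2r^2A_Q\chi^2/f_Q\ge0 .
\]
For small $\lambda\ne0$ we get $0<q(1)<\sqrt3$. So $f_r(0,1)>0$, and the planes just inside $r=1$ are trapped. Integrating \eqref{mass}, and then integrating by parts, gives
\begin{align*}
2M&=1+Q^2+\int_1^\infty\Big(r^2f|\psi|^2-2qq_r\Big(1-\frac1r\Big)\Big)dr\\
&=1+Q^2+\lambda^2I_Q[\chi]+O(\lambda^4).
\end{align*}
Hence $2M<1+Q^2\le4$. Both \eqref{hyp} and \eqref{pen} hold for $r_0$ slightly below $1$. If $Q=\sqrt3$, then $\mathcal R=16/M^4>1$.

It remains to find $\chi$. For $Q=\sqrt3$ we have $f_Q=(r-1)^2(r^2+2r+3)/r^2$. Taking $\chi=\chi_0((r-1)/\varepsilon)$ and letting $\varepsilon\to0$,
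\[
\varepsilon^{-1}I_{\sqrt3}[\chi]\to\int_0^\infty\Big(6x^2\chi_0'^2-\frac{e^2}2\chi_0^2\Big)dx .
\]
The sharp constant in Hardy's inequality $\int x^2\chi_0'^2\ge\frac14\int\chi_0^2$ shows that this is negative for some $\chi_0$ when $e^2>3$. By continuity, the same $\chi$ works for $Q$ slightly below $\sqrt3$.
\end{proof}

The inequality $I_Q<0$ is the usual criterion for a brane to be below its superconducting transition, and $e^2>3$ is the familiar near-horizon threshold \cite{HSC,HR}. The proof shows that \emph{every} such brane has arbitrarily small perturbations which keep their hair forever and lose their Cauchy horizon.

Two comments relate this to \cite{HLPY}. First, the ratio $\mathcal R$ was measured there on the apparent horizon, with local mass $m+q^2/2r$ and charge $q$. At any point with $f=0$ this ratio is automatically at most $1$, because $2m+q^2/r=r^3+q^2/r$. The ratio at infinity can exceed $1$, as we have just seen, and still no singularity is exposed.

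Second, in \cite{HLPY} the radius is linear in the advanced null coordinate along the initial outgoing ray. That coordinate therefore diverges when the ray reaches the boundary, which takes a \emph{finite} boundary time. The null surface identified there as a Cauchy horizon is an ingoing ray from that boundary point. By Proposition~\ref{p:glob}, solutions with smooth data and Dirichlet conditions are smooth across such rays. This would account for the weak mass inflation that was observed. Our theorem concerns the horizon at infinite boundary time.

\section{Discussion}\label{s:dis}

We have related the outside of a time-dependent charged black-brane to its inside. For the model of \cite{HLPY} we have proved the following.
\begin{itemize}
\item Weak cosmic censorship holds for all data with a trapped plane.
\item If $M<2r_0^3$, the horizon stays non-extremal and the exterior approaches the static branes of the same mass and charge. For overcharged data the cloud is permanent, and it has no persistent finite-frequency oscillation.
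\item Under the same hypothesis, any cloud that survives removes the Cauchy horizon. This extends the static no-inner-horizon theorems to an open set of dynamical spacetimes, on which strong cosmic censorship holds.
\end{itemize}

Several questions remain. We have not treated $M\ge2r_0^3$ beyond Proposition~\ref{p:glob}, nor perturbations that break the planar symmetry. We have not shown that the hairy limit is independent of the sequence $v_n$. We have also not determined whether the singularity is everywhere spacelike and of Kasner type, as in the static solutions of \cite{LV}. Finally, when $\phi_H\to0$ and $Q\neq0$, the fate of the Cauchy horizon should depend on the rate of decay, which we have not estimated.

\appendix
\section*{Appendix: Existence and constraints}

\paragraph{Constraints.} Define
\[
Z_1=Lq-er^2\Im(\bar\phi\Pi),\qquad Z_2=rN\Big(Lf-\frac{h_r}2f\Big)+2r^2|\Pi|^2 .
\]
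Differentiating with \eqref{rad}--\eqref{w2} and $\partial_rL=L\partial_r+\frac12h_r\partial_r$ gives
\[
\partial_rZ_1=0,\qquad\partial_rZ_2=-\frac{2Nq}{r^2}Z_1 .
\]
So \eqref{con} holds at all $r$ if it holds at one. We also have
\[
Z_2=-2N\Big(m_v-\frac{r^2|\Pi|^2}N+\frac{r^2hf|\psi|^2}4\Big).
\]
Since $M$ and $Q$ are constant, $\phi=O(r^{-3})$ and $\Pi=O(r^{-2})$, both $Z_1$ and $Z_2$ vanish at infinity. The transverse Einstein equation then follows from the contracted Bianchi identity.

\paragraph{Local existence.} We reduce the system to one transport equation, in the spirit of \cite{Chr}. Put $z=1/r$, $\eta=z^2h$ and $\xi=\phi_{zz}/z$. Then
\[
\frac\phi{z^3}=\int_0^1t(1-t)\,\xi(tz)\,dt,\qquad\frac{\phi_z}{z^2}=\int_0^1t\,\xi(tz)\,dt .
\]
Equations \eqref{rad} become
\begin{gather*}
N_z=-z|\phi_z|^2N,\qquad q_z=-ez^{-2}\Im(\bar\phi\phi_z),\qquad A_z=-qN,\\
\eta=1-2Mz^3+z^3\int_0^z\big[3(1-N)z^{-4}+q^2N\big]dz .
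\end{gather*}
Equation \eqref{w1} reads $z\Pi_z-\Pi+\frac12\eta\phi_z-\frac{ie}2zA_z\phi=0$. It holds automatically at $z=0$, so it is equivalent to its $z$-derivative. That derivative is
\begin{equation}\label{xi}
\Big(\partial_v-\frac\eta2\partial_z+ieA\Big)\xi=\eta_z\xi+(z\eta_{zz}-\eta_z)\frac{\phi_z}{2z^2}+\frac{ie}{2z^2}\big(A_z\phi-zA_{zz}\phi-3zA_z\phi_z\big).
\end{equation}
All coefficients are built from products, exponentials and radial averages of $\xi$, and they are regular at $z=0$. They are locally Lipschitz in the supremum norm of $\xi$. Their $C^j$ norms grow at most linearly in that of $\xi$ when $\sup|\xi|$ is bounded, and the speed $\eta$ is smoother than $\xi$.

We solve on $r\ge\max(r_E(v),r_1)$, where $0<r_1\le r_0$. Characteristics leave this region at $z=0$, where $\eta=1$. Its inner boundary is either a characteristic or, by \eqref{star}, a trapped line through which characteristics leave. So no boundary data are needed. The standard iteration along characteristics gives a unique smooth solution, which continues as long as $\xi$ is bounded.

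\paragraph{Continuation.} Fix a finite time $T$. Constants may now depend on $T$ and $r_1$. We integrate $Z_2=0$ over $[0,T]\times[R,2R]$ and use $0<m\le M$ and \eqref{far}. This shows that $p(v)=\|\Pi(v,\cdot)\|_{L^2(R,2R)}$ is square integrable on $[0,T]$.

Let $\Psi(v)=\sup_{r\le2R}|\psi|$. Equations \eqref{w1} and \eqref{near} give $|\Pi|\le C(1+p+\Psi)$ for $r\le2R$. Rays in this region stay in it when followed backwards. So \eqref{w2} and Gr\"onwall's inequality bound $\Psi$.

For $r\ge2R$ we write \eqref{w2} as
\[
D_L(r^3\psi)=N\Big(\frac{q^2}{2r^3}-\frac{3m}{r^2}\Big)r^3\psi-r^2\Pi-\frac{ie}2qNr\phi .
\]
Along a ray in this region, $dv\le C\,dr/r^2$, and $\int r^2|\Pi|^2dv\le M$ by \eqref{mass}. Hence $\int r^2|\Pi|\,dv\le Cr^{1/2}$, and so $r^3|\psi|\le Cr^{1/2}$. Thus $\phi_z=-r^2\psi$ is bounded on the whole region.

It follows that $A_z$ and $z^2A_{zz}$ are bounded, and so are
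\[
\eta_z=N(q^2z^3-6mz^2),\qquad z\eta_{zz}-\eta_z=\eta_z+\partial_z\big[N(q^2z^4-3)\big].
\]
The right side of \eqref{xi} is therefore at most $C\sup|\xi|$, and Gr\"onwall's inequality bounds $\xi$ on $[0,T]$. Since $T$ and $r_1$ are arbitrary, the solution exists on all of $\mathcal D$.

\end{document}
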